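\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts,mathrsfs}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Prop}[Theo]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\WW}{\mathscr W}

\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Quasi-complete (LF)-spaces and diametral dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grothendieck asked in 1955 whether every quasi-complete (LF)-space is complete. We show that this is true
whenever the diametral dimension contains an unbounded sequence, in particular for nuclear spaces, and that it is false in general.
The counterexample is an explicit Schwartz and Montel space with hilbertizable steps. Its diametral dimension is exactly $\ell^\infty$.
\end{abstract}

\maketitle

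\section{Inductive limits and Kolmogorov widths}

An {\em (LF)-space} $X=\ind X_n$ over $\K\in\{\R,\C\}$ is the union of an increasing sequence of Fr\'echet spaces $X_n$ with continuous inclusions, called its {\em steps}.
It carries the finest locally convex topology making all maps $X_n\to X$ continuous, which we require to be Hausdorff.
An absolutely convex set is thus a $0$-neighbourhood if and only if its trace on each step is one. If the steps are Banach spaces one speaks of an (LB)-space.

The space $X$ is {\em quasi-complete} if its closed bounded subsets are complete, and {\em regular} if every bounded set is contained and bounded in some step. We have
\[
  \text{complete}\ \Longrightarrow\ \text{quasi-complete}\ \Longrightarrow\ \text{regular},
\]
the second implication being a consequence of Grothendieck's factorization theorem. In \cite[chapitre II, p.\ 137, question non r\'esolue 9]{Gr55}
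Grothendieck asked whether the first implication can be reversed.
He had proved this for (DF)-spaces \cite{Gr54}, so no (LB)-space can be a counterexample. The question whether even all regular (LF)-spaces are complete
is commonly attributed to him as well, see \cite[p.\ 78]{Bi88} and \cite[problem 13.8.6]{PCB}.

Positive answers are known under assumptions on the steps. They hold for strict and, more generally, for acyclic limits (Palamodov \cite{Pa71}) and
for limits of K\"othe sequence spaces (Vogt \cite{Vo92}). The result closest to ours is due to Wengenroth \cite[theorem 3.3]{Wen96}: a regular (LF)-space with Montel steps is complete.
Incomplete Montel spaces have been known since K\=omura \cite{Ko64}, but not among (LF)-spaces. A recent account of the problem, with a warning about several
published solutions which have gaps, is given by Wegner \cite{Weg25}.

The main result of this paper, theorem \ref{main}, is a negative answer to Grothendieck's question. We first prove a positive result which tells how close to nuclearity a counterexample can be.

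For absolutely convex sets $V,U\subseteq X$ and $d\in\N_0$, the {\em Kolmogorov width} $\delta_d(V,U)$ is the infimum of all $\delta>0$ such that
$V\subseteq \delta U+H$ for some subspace $H$ with $\dim H\le d$. A set $V$ absorbed by $U$ is precompact for the gauge of $U$ precisely when $\delta_d(V,U)\to0$.
We need the classical {\em diametral dimension} and a variant introduced by Demeulenaere, Frerick, and Wengenroth \cite{DFW16}:
\begin{align*}
  \Delta(X)&=\{\xi\in\R^{\N_0}: \forall\, U\ \exists\, V\quad \xi_d\,\delta_d(V,U)\to0\},\\
  \Delta_b^\infty(X)&=\{\xi\in\R^{\N_0}: \forall\, U\ \forall\, B\quad \textstyle\sup_d|\xi_d|\,\delta_d(B,U)<\infty\}.
\end{align*}
Here $U,V$ run through the absolutely convex $0$-neighbourhoods and $B$ through the absolutely convex bounded sets.
Clearly $\Delta(X)\subseteq\Delta_b^\infty(X)$. Schwartz spaces are those with $\ell^\infty\subseteq\Delta(X)$, and the diametral dimension of a nuclear space
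contains the sequence $\xi_d=d$, see \cite{Mi61}.

Our starting point is the idea behind \cite[proposition 1.1]{DFW16}. If a rate of approximation fails for each member of a shrinking sequence of sets,
then this is witnessed by a finite subset of each of them, and the finite sets can be glued into a single bounded set.
We apply it to polars, where gluing produces an equicontinuous set. Polars are always taken in $X'$.
The following form of the gluing argument is well known, compare \cite[section 8.1]{PCB}.

\begin{Prop}\label{glue}
Let $X=\ind X_n$ and let $W_1\subseteq W_2\subseteq\cdots$ be absolutely convex subsets of $X$ such that $W_n\cap X_n$ is a $0$-neighbourhood of $X_n$.
\begin{enumerate}
\item[(a)] If $\Phi_n\subseteq W_n^\circ$ are finite sets, then $\bigcup_n\Phi_n$ is equicontinuous.
\item[(b)] If all $W_n$ are closed, then every bounded set is contained in some $nW_n$.
\end{enumerate}
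\end{Prop}

\begin{proof}
For each $m$, all but finitely many elements of $\bigcup_n\Phi_n$ lie in $W_m^\circ$. The union is therefore equicontinuous on each step and hence on $X$.

If (b) failed for a bounded set $B$, the bipolar theorem would give $x_n\in B$ and $f_n\in W_n^\circ$ with $|f_n(x_n)|>n$. This contradicts (a).
\end{proof}

For $W\subseteq X$ we write $\|y\|_W=\sup\{|f(y)|:f\in W^\circ\}\in[0,\infty]$.

\begin{Prop}\label{finitesum}
Let $X=\ind X_n$ be a regular (LF)-space such that $\Delta_b^\infty(X)$ contains an unbounded sequence. Let $U_n$ be absolutely convex $0$-neighbourhoods of $X_n$ and
$W_n=U_1+\cdots+U_n$. For every null sequence $(y_l)_l$ in $X$ there is $n$ with $\lim_l\|y_l\|_{W_n}=0$.
\end{Prop}

\begin{proof}
Let $\xi\in\Delta_b^\infty(X)$ be unbounded. The absolutely convex hull $B$ of the $y_l$ is bounded in some step $X_{n_0}$, so
$C_n=\sup_l\|y_l\|_{W_n}$ is finite for $n\ge n_0$. Suppose that the assertion fails. For each $n\ge n_0$ there is then $c_n\in(0,C_n)$ with $\|y_l\|_{W_n}>c_n$ for infinitely many $l$.
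Choose $d_n$ with $|\xi_{d_n}|c_n\ge4n$.

Fix $n\ge n_0$. By comparison of volumes there is $N\in\N$ such that, in any seminormed space of dimension at most $d_n$, a ball of radius $2C_n$ does not contain $N$ points with
mutual distances at least $c_n/4$. Since $y_l\to0$ weakly, we can successively choose indices $l_1<\cdots<l_N$ and $f_1,\dots,f_N\in W_n^\circ$ with
\[
  |f_\mu(y_{l_\mu})|>c_n\quad\text{and}\quad |f_\mu(y_{l_\nu})|<c_n/4\quad\text{for }\nu>\mu.
\]
Put $\Phi_n=\{f_1,\dots,f_N\}$ and $r_n=\max_\mu|f_\mu|$. For the seminorm $r_n$ the points $y_{l_\mu}$ lie in the ball of radius $C_n$ and have mutual distances at least $3c_n/4$.
They cannot all lie within distance $c_n/4$ of a subspace of dimension at most $d_n$, because the approximating points would contradict the choice of $N$. Hence
\[
  \delta_{d_n}(B,\{r_n\le1\})\ge c_n/4.
\]

By proposition \ref{glue}, the set $U=\bigcap_{n\ge n_0}\{r_n\le1\}$ is a $0$-neighbourhood of $X$. It satisfies $|\xi_{d_n}|\,\delta_{d_n}(B,U)\ge n$ for all $n\ge n_0$,
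which is impossible for $\xi\in\Delta_b^\infty(X)$.
\end{proof}

An (LF)-space is {\em sequentially retractive} if each of its null sequences is a null sequence in some step.
Wengenroth \cite{Wen96} proved that such spaces are acyclic, and acyclic (LF)-spaces are complete by \cite{Pa71}; see also \cite[chapter 6]{Wen03}.
Together with the usual diagonal argument for Mackey convergence this yields:

\begin{Theo}\label{positive}
Let $X$ be a regular (LF)-space such that $\Delta(X)$, or merely $\Delta_b^\infty(X)$, contains an unbounded sequence. Then $X$ is sequentially retractive and hence complete.
In particular, every regular nuclear (LF)-space is complete.
\end{Theo}

\begin{proof}
Let $y_l\to0$ in $X$. In each step $X_n$ fix a countable basis of absolutely convex $0$-neighbourhoods. Let $\WW$ be the set of all sums $W=U_1+\cdots+U_n$ such that
each $U_m$ belongs to the $m$-th basis and $\|y_l\|_W\to0$. As $\WW$ is countable, there are scalars $0<\lambda_l\to\infty$ with $\lambda_l\|y_l\|_W\to0$ for all $W\in\WW$.

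Given a closed absolutely convex $0$-neighbourhood $U$ of $X$, choose basic neighbourhoods $U_n\subseteq2^{-n}U$. By proposition \ref{finitesum}, one of the sums
$W=U_1+\cdots+U_n$ belongs to $\WW$. For large $l$ we get $\lambda_ly_l\in W^{\circ\circ}\subseteq U$. Thus $(\lambda_ly_l)_l$ is bounded in $X$ and, by regularity, in some step.
In this step $y_l\to0$.
\end{proof}

For nuclear {\em steps} the last assertion is covered by \cite{Wen96}. In theorem \ref{positive} nothing is assumed about the steps.

\section{An incomplete Schwartz space}

The counterexample consists of flows on a directed graph. The sets of vertices and edges are
\[
  S=\{(i,j)\in\N^2:i<j\}\quad\text{and}\quad \Pi=\{((i,j),(k,l))\in S^2: j<k\}.
\]
Throughout, $s=(i,j)$ and $t=(k,l)$, so that an edge $(s,t)$ is the same as a quadruple $i<j<k<l$. We say that $s$ lies in {\em row} $i$.
Only finitely many edges end at a given vertex. There are at most $l^3/6$ edges with a given $l\ge4$, whence $\sum_\Pi l^{-6}\le1$.

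We consider triples $x=(a,u,v)\in\K^S\times\K^\Pi\times\K^\Pi$. One may think of $v_{st}$ as the amount leaving $s$ for $t$, of $u_{st}$ as the amount arriving there,
and of $a_s$ as the strength of a source at $s$. For $n,M\in\N$ put
\begin{align*}
  q_M(x)^2&=\sum_{s:\ i<M}j^{2M}|a_s|^2+\sum_{(s,t):\ j<M}l^{2M}|v_{st}|^2+\sum_{(s,t):\ l<M}|u_{st}|^2,\\
  \rho_{n,M}(x)^2&=\sum_{(s,t):\ i<M,\ k>n}k^{2M}l^6|u_{st}|^2.
\end{align*}
Both expressions increase with $M$, and $\rho_{n,M}$ decreases with $n$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
  \sum_{(s,t):\ i<M,\ k>n}k^M|u_{st}|\le\rho_{n,M}(x),
\end{equation}
and likewise $\sum_t|v_{st}|\le q_{j+1}(x)$ for each vertex $s$.

Let $F$ be the Fr\'echet space of all triples for which every $q_M$ is finite. We call $x\in F$ {\em balanced at $s$} if
\[
  u_{st}=v_{st}\ \text{ for all edges $(s,t)$}\quad\text{and}\quad a_s=\sum_{t:\,(s,t)\in\Pi}v_{st}-\sum_{r:\,(r,s)\in\Pi}u_{rs}.
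\]
These equations are given by continuous linear forms on $F$. Therefore
\[
  F_n=\{x\in F: x\text{ is balanced at all vertices in rows }i>n\}
\]
is a closed subspace. Our steps are
\[
  E_n=\{x\in F_n:\rho_{n,M}(x)<\infty\text{ for all }M\}
\]
with the seminorms $p_{n,M}=(q_M^2+\rho_{n,M}^2)^{1/2}$, $M\in\N$. They are separable Fr\'echet spaces, and they are {\em hilbertizable}, i.e., their seminorms come from semi-scalar products.
The inclusions $E_n\subseteq E_{n+1}\subseteq F$ are continuous. Thus $E=\ind E_n$ is an (LF)-space which is continuously included in $F$. It contains all finitely supported triples.

The interplay of product and direct sum topologies in this definition is in the tradition of Grothendieck's examples of badly located subspaces
\cite[8.6.12 and 8.6.13]{PCB}, and the filter used in proposition \ref{incomplete} is familiar from Arens' countable topological space.

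\begin{Prop}\label{regular}
$E$ is regular and quasi-complete.
\end{Prop}

\begin{proof}
Let $B\subseteq E$ be bounded. For fixed $M$ the sets
\[
  D_{n,M}=\{x\in E\cap F_n:\rho_{n,M}(x)\le1\}
\]
are absolutely convex and increase with $n$, and $D_{n,M}$ contains a $0$-neighbourhood of $E_n$. They are closed in $E$ since $\rho_{n,M}$ is lower semicontinuous on $F$.
By proposition \ref{glue} there are $n_M\in\N$ with $B\subseteq n_MD_{n_M,M}$.

Put $m=n_1$ and $n=\max\{m,n_{m+1}\}$. Then $B\subseteq F_m\subseteq F_n$, and we claim that $B$ is bounded in $E_n$.
Every $q_M$ is continuous on $E$ and thus bounded on $B$, so it remains to bound $\rho_{n,M}(x)$ for $x\in B$.
Let $N=\max\{n_M,M+3\}$. We split the edges occurring in $\rho_{n,M}(x)^2$ into three classes.
\begin{itemize}
\item Those with $k>N$ contribute at most $\rho_{n_M,M}(x)^2\le n_M^2$.
\item Those with $k\le N$ and $i\le m$ contribute at most $N^{2M}\rho_{n,m+1}(x)^2\le N^{2M}n^2$.
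\item For those with $k\le N$ and $i>m$ we have $u_{st}=v_{st}$, $j<N$, and $k^{2M}l^6\le l^{2N}$. They contribute at most $q_N(x)^2$.
\end{itemize}
This proves regularity.

Being hilbertizable, the steps are reflexive. Every bounded subset of $E$ is therefore relatively weakly compact in a step, and hence in $E$.
So $E$ is semi-reflexive, and semi-reflexive spaces are quasi-complete.
\end{proof}

Denote by $e_s$ and $e_{st}$ the unit vectors of $\K^S$ and $\K^\Pi$, and put $x_s=(e_s,0,0)\in E_i$. For an increasing sequence $K=(K_n)_n$ of integers with $K_n>n$ let
\[
  J_K=\{(i,j)\in S: i\ge K_1\text{ and }j\ge K_i\}.
\]
These sets form a filter basis on $S$. For each continuous seminorm $p$ on $E$ we can choose such a sequence $K$ and constants $C_n$ with
\begin{equation}\label{adapted}
  p\le C_n\,p_{n,K_n}\quad\text{on }E_n\text{ for all }n\in\N.
\end{equation}

\begin{Prop}\label{incomplete}
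If \eqref{adapted} holds, then $p(x_s-x_{s'})=0$ for all $s,s'\in J_K$. The Cauchy filter generated by the sets $\{x_s:s\in J_K\}$ does not converge in $E$.
\end{Prop}

\begin{proof}
For an edge $(s,t)$ with $s,t\in J_K$ we write
\[
  x_s-x_t=(e_s-e_t,\,e_{st},\,e_{st})-(0,0,e_{st})-(0,e_{st},0).
\]
The first triple is balanced everywhere. It belongs to $E_1$, and $p_{1,K_1}$ vanishes on it because $i\ge K_1$.
The second is balanced except at $s$. It belongs to $E_i$, and $p_{i,K_i}$ vanishes on it because $j\ge K_i$.
The third is balanced except at $s$ and $t$. It belongs to $E_k$, and $p_{k,K_k}$ vanishes on it because $l\ge K_k$ and because $\rho_{k,K_k}$ ignores edges ending in row $k$.
Hence $p(x_s-x_t)=0$. Any two vertices of $J_K$ are joined by edges to a common $t\in J_K$, which gives the first assertion.

Since $q_M(x_s)=0$ for $i\ge M$, the filter converges to $0$ in $F$. So $0$ is the only possible limit in $E$, and it suffices to find $\sigma\in E'$ with $\sigma(x_s)=1$ for all $s$.
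For $x\in E_n$ we compare the sources in the first $n$ rows with the flow out of these rows:
\[
  \sigma_n(x)=\sum_{s:\ i\le n}a_s-\sum_{(s,t):\ i\le n<k}u_{st}.
\]
By the Cauchy--Schwarz inequality and \eqref{CS}, both series converge absolutely and $\sigma_n$ is continuous on $E_n$. For $x\in E_n$ we have
\[
  \sigma_{n+1}(x)-\sigma_n(x)=\sum_{s:\ i=n+1}a_s-\sum_{(s,t):\ i=n+1}u_{st}+\sum_{(s,t):\ k=n+1}u_{st},
\]
where the last two series converge absolutely by \eqref{CS} with $M=n+2$. Summing the balance equations over row $n+1$ shows that the right hand side is $0$.
The $\sigma_n$ thus define a continuous linear form $\sigma$ on $E$, and $\sigma(x_s)=\sigma_i(x_s)=1$.
\end{proof}

Propositions \ref{regular} and \ref{incomplete} already answer Grothendieck's question. To see that the example lies on the border of theorem \ref{positive} we estimate its Kolmogorov widths.

\begin{Prop}\label{schwartz}
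$E$ is a Schwartz space.
\end{Prop}

\begin{proof}
Let $p$ be a continuous seminorm on $E$ with closed unit ball $U$, and choose $K_n$ and $C_n$ as in \eqref{adapted}. It is enough to find, for each $n$,
an absolutely convex $0$-neighbourhood $V_n$ of $E_n$ with $\delta_d(V_n,U)\to0$. Indeed, after shrinking we have $V_n\subseteq2^{-n}U$. Then
$V=\bigcup_N(V_1+\cdots+V_N)$ is a $0$-neighbourhood of $E$ with $V\subseteq V_1+\cdots+V_N+2^{-N}U$ for every $N$, so that $\delta_d(V,U)\to0$.

Fix $n$ and put
\[
  m=K_n,\qquad M=K_m+1,\qquad V_n=\{x\in E_n:p_{n,M}(x)\le1\}.
\]
For $L\ge m$ let $H_L$ be the finite-dimensional space of all triples supported on the vertices with $j\le K_L$ and the edges with $l\le K_L$. We will show
\begin{equation}\label{width}
  V_n\subseteq\frac{2(C_n+C_m)}{L}\,U+H_L,
\end{equation}
which implies $\delta_d(V_n,U)\to0$ as $L$ is arbitrary.

Let $x=(a,u,v)\in V_n$ and let $\Gamma$ be the set of edges with $i\ge m$ or $k>L$. We define $x'=(a',u',v')$ as follows. The families $u'$ and $v'$ agree with $u$ and $v$ on $\Gamma$ and vanish elsewhere.
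In rows $i\le n$ we put $a'_s=0$, and in rows $i>n$ we put $a'_s=\sum_tv'_{st}-\sum_ru'_{rs}$.

To see that $x'\in E_n$ we only have to check that $a'$ decreases rapidly along each row $h>n$.
If $h>L$, all edges starting or ending in row $h$ belong to $\Gamma$, so $a'=a$ in this row. Let $n<h\le L$.
On the edges starting in row $h$ we have $v=u$, and their contribution decreases rapidly by \eqref{CS}, since $j<k$.
The edges of $\Gamma$ ending in row $h$ have $i\ge m>n$, so again $u=v$ on them. They start at finitely many vertices, and their contribution decreases rapidly because all $q_N(x)$ are finite.

No edge of $\Gamma$ ends in a row with index less than $m$, and the edges of $\Gamma$ starting in such a row have $k>L$. For $N\le M$ we thus obtain from \eqref{CS}
\begin{equation}\label{rows}
  \Big(\sum_{s:\ i<m}j^{2N}|a'_s|^2\Big)^{1/2}\le\sum_{(s,t):\ i<m,\ k>L}k^N|u_{st}|\le L^{N-M}.
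\end{equation}
All other non-zero terms of $p_{n,m}(x')^2$ belong to edges with $i<m$ and hence with $l>k>L$. Their weights in $p_{n,M}^2$ are at least $L^2$ times those in $p_{n,m}^2$.
Together with \eqref{rows} for $N=m$ this gives $p_{n,m}(x')\le2/L$, and therefore
\[
  p(x')\le 2C_n/L.
\]

It remains to treat $x-x'=(b,u'',v'')$. Here $b$ vanishes in the rows $i>L$, and $u''$, $v''$ are supported on edges with $i<m$ and $k\le L$.
Modulo $H_L$, this triple is the sum of
\begin{align*}
  y_1&=(b\,\mathbf 1_{\{i<m,\ j>K_L\}},\ 0,\ v''\,\mathbf 1_{\{l>K_L\}})\in E_m,\\
  y_2&=(0,\ u''\,\mathbf 1_{\{l>K_L\}},\ 0)\in E_L,\\
  y_3&=(b\,\mathbf 1_{\{m\le i\le L,\ j>K_L\}},\ 0,\ 0)\in E_L.
\end{align*}
By \eqref{rows} for $N=M$ we have $q_M(y_1)\le q_M(x)+1\le2$. Since $K_m=M-1$ and $K_L>L$, this yields
\[
  p(y_1)\le C_m\,q_{M-1}(y_1)\le C_m\,q_M(y_1)/L\le2C_m/L.
\]
Next, $p_{L,K_L}(y_2)=0$ and hence $p(y_2)=0$. Finally, $y_3=\sum_s b_sx_s$, where the sum runs over $m\le i\le L$ and $j>K_L$. This series converges in $E_L$, and $\sum_s|b_s|<\infty$.
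All these vertices belong to $J_K$, and so does $s_0=(L,K_L)$. Proposition \ref{incomplete} gives
\[
  p\Big(y_3-\Big(\sum_sb_s\Big)x_{s_0}\Big)=0.
\]
As $x_{s_0}\in H_L$, we have proved \eqref{width}.
\end{proof}

Putting the three propositions together we arrive at the announced result.

\begin{Theo}\label{main}
There is a quasi-complete (LF)-space $E$ which is not complete. It is separable, it has hilbertizable steps, it is a Schwartz space and a Montel space, and
\[
  \Delta(E)=\Delta_b^\infty(E)=\ell^\infty.
\]
\end{Theo}

\begin{proof}
Only the Montel property and the diametral dimensions remain to be checked. Bounded subsets of a Schwartz space are precompact, so those of $E$ are relatively compact by quasi-completeness,
and (LF)-spaces are barrelled. Proposition \ref{schwartz} gives $\ell^\infty\subseteq\Delta(E)\subseteq\Delta_b^\infty(E)$. Since $E$ is regular and incomplete,
theorem \ref{positive} gives $\Delta_b^\infty(E)\subseteq\ell^\infty$.
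\end{proof}

Thus the unbounded sequence in theorem \ref{positive} cannot be dispensed with, even for Schwartz spaces. The example also marks the limits of \cite[theorem 3.3]{Wen96}.
The Montel property of the steps can be replaced neither by their reflexivity nor by the Montel property of the limit, nor by both together.

For reduced projective limits of sequences of strong duals of Fr\'echet--Montel spaces, barrelledness implies bornologicity by the results of Vogt and Wengenroth, see \cite{Wen96}.
Passing to the dual of $E$ shows that this does not extend to duals of hilbertizable Fr\'echet spaces:

\begin{Cor}
There is a reduced projective limit of a sequence of (LB)-spaces with Hilbert steps which is barrelled but not bornological.
\end{Cor}

\begin{proof}
Since $E$ is regular, its strong dual $E'_\beta$ is the projective limit of the spaces $(E_n)'_\beta$. These are (LB)-spaces with Hilbert steps, as $E_n$ is hilbertizable and thus reflexive and distinguished.
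The restriction maps $E'\to (E_n)'_\beta$ have dense range because $E_n$ is reflexive and $E$ is Hausdorff.
Since $E$ is a Montel space, $E'_\beta$ is barrelled and has strong dual $E$. If $E'_\beta$ were bornological, $E$ would be complete.
\end{proof}

\end{document}
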